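\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\def\theenumi{\roman{enumi}}
\def\labelenumi{(\theenumi)}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title[Wild 2--spheres and locally flat approximation]{Wild 2--spheres,
flat connections and locally flat approximation in 4--space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

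\begin{abstract}
A topological embedding of the 2--sphere in 4--space is constructed
which is not a limit of locally flat embeddings, even if the
approximating spheres are also allowed knotted cone points. It follows
that the locally flat embeddings are nowhere dense among all embeddings
of the 2--sphere in 4--space. The obstruction is a mod~2 count of flat
$SU(2)$--connections, carried out in a finite dimensional model which
requires no smooth structure.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers, in the negative, the question of whether every
2--sphere in 4--space can be approximated by locally flat ones. Bing
\cite{Bi} proved that every topological embedding of a closed surface
in 3--space is a uniform limit of piecewise linear (PL) embeddings.
There are analogous theorems in codimension at least three \cite{Mi}
and, with locally flat approximations, in codimension one \cite{AC,An}.
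In codimension two (see Chapter~6 of \cite{DV}) the answer depends on
the manifold being embedded. Venema \cite{V} showed that an embedding in
$\R^4$ of a compact connected surface with non-empty boundary always has
locally flat PL approximations. Matsumoto \cite{Ma} constructed closed
surfaces with no locally flat approximations, by a method which requires
positive genus (compare Section~5 of \cite{FL}). For the 2--sphere,
Hayden and Piccirillo \cite{HP} showed that PL approximation can fail,
but their spheres are themselves locally flat and the obstruction comes
from the smooth structure. The locally flat problem for the 2--sphere
appears to have remained open.

Call an embedding {\em tame} if it is locally flat except at finitely
many points, where it is a cone on a knot. This purely topological
notion includes both locally flat and PL embeddings.

\begin{thm}\label{main-thm}
There is a topological embedding $e\colon S^2\to\R^4$ which is not a
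uniform limit of tame embeddings. Moreover:
\begin{enumerate}
\item $e$ can be chosen to be a homotopy equivalence into the interior
of a compact smooth 4--manifold $U\subset\R^4$, while no tame embedding
$S^2\to\inte U$ is a homotopy equivalence;
\item in the space of all topological embeddings $S^2\to\R^4$, with the
uniform topology, those which are not limits of tame embeddings form an
open dense set.
\end{enumerate}
\end{thm}

In particular, the failure of approximation cannot be repaired by
changing the smooth structure near the sphere. The sphere in (i) is
explicit, and is locally flat away from two circles.

\subsubsection*{Remark}
Compact 4--manifolds homotopy equivalent to $S^2$ and having no PL spine
were found by Levine and Lidman \cite{LL}, and later in \cite{HP}. The
examples of \cite{HP} do have tame spines, as do infinitely many of
those in \cite{LL}, by work of Kim and Ruberman \cite{KR}.

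\subsection*{Normal generators}
The proof of Theorem~\ref{main-thm} plays a construction against an
obstruction, both of which concern the following 3--manifold. Let $Y$ be
the Brieskorn homology sphere $\Sigma(7,8,9)$, let $J\subset Y$ be a
regular Seifert fiber with exterior $E$, and let $M$ be the double
of~$E$.

\begin{lem}\label{wild-lem}
There is a compact smooth 4--manifold $U\subset S^4$ with
$\partial U\cong M$, and a topologically embedded 2--sphere
$S\subset\inte U$ whose inclusion is a homotopy equivalence.
\end{lem}

Lemma~\ref{wild-lem} is an application of Giffen's shift-spinning
technique (see \cite{DV}), in the form of the mapping swirls of Ancel
and Guilbault \cite{AG}. From a tame sphere in place of $S$ one can
build a homology circle bounded by $M$ whose fundamental group is
normally generated by a meridian. The second lemma rules this out.

\begin{lem}\label{weight-lem}
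Let $W$ be a compact oriented topological 4--manifold with the integral
homology of a circle and with $\partial W\cong M$. Then $\pi_1W$ is not
the normal closure of a single element.
\end{lem}

The manifold $M$ does bound the homology circle $E\times I$. It is
therefore homology cobordant to $S^1\times S^2$, and no invariant of
homology cobordism can prove Lemma~\ref{weight-lem}.

\subsubsection*{Remark}
The group $\pi_1E$ maps onto $\Z_7*\Z_8*\Z_9$, so for $W=E\times I$ the
lemma is a case of the Scott--Wiegold conjecture. Howie \cite{Ho} proved
that conjecture by an equivariant degree argument for representations in
$SU(2)$, in the spirit of Gerstenhaber and Rothaus \cite{GR}. Here the
group $\pi_1W$ is unknown, and Poincar\'e duality has to substitute for
a presentation. Capping off a Seifert manifold and counting reducible
connections as the ends of a moduli space is an idea of Fintushel and
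Stern \cite{FS}. Their use of the self-duality equations needs a smooth
structure, so we instead discard a definite part of a finite system of
equations satisfying a quadratic identity. A similar device is used by
Borisov and Joyce \cite{BJ} for sheaves on Calabi--Yau four-folds.

\subsection*{Outline}
Section~\ref{sec:wild} describes neighborhoods of tame spheres,
constructs wild disks and proves Lemma~\ref{wild-lem}. The count of flat
connections is made in Section~\ref{sec:count}, and is applied in
Section~\ref{sec:weight} to prove Lemma~\ref{weight-lem}.
Theorem~\ref{main-thm} is deduced in Section~\ref{sec:main}. Throughout,
$I=[0,1]$ and $S^4=\R^4\cup\infty$.

\section{Tame spheres and wild disks}\label{sec:wild}

This section collects the geometric material. Background on topological
4--manifolds can be found in \cite{FQ}.

\subsection{Tame spheres}\label{tame-subsec}

\begin{defi}
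A topological embedding $S^2\to S^4$ with image $S'$ is {\em tame} if
every $p\in S'$ has a neighborhood $B$ such that $(B,B\cap S')$ is
homeomorphic to the cone, with vertex $p$, on a smooth knot $(S^3,k)$.
\end{defi}

By compactness, a tame sphere $S'$ is locally flat off a finite set,
which we may take to be non-empty. Choose small disjoint cones with
bicollared boundaries about these points. The rest of $S'$ is a locally
flat planar surface, so it has a normal disk bundle by 9.3 of \cite{FQ}.
The union $N$ of this bundle with the cones is a compact topological
4--manifold with bicollared boundary. It deformation retracts to $S'$,
and can be chosen inside any given neighborhood of $S'$.

The boundary $\partial N$ is the product of a planar surface with a
circle, with knot exteriors attached so that their meridians are circle
factors. Killing the circle factor kills the knot groups, and hence also
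the boundary curves of the planar surface. Thus {\em $\pi_1\partial N$
is normally generated by one element}.

\subsection{Mazur manifolds}\label{mazur-subsec}
A {\em Mazur manifold} $C$ is a contractible smooth 4--manifold obtained
from $S^1\times B^3$ by attaching one 2--handle. The attaching circle
$P\subset S^1\times S^2$ can be oriented to have {\em degree} one,
meaning that its projection to $S^1$ has degree one. We need two facts.
Mazur \cite{Mz} showed that $C\times I\cong B^5$. Casson and Harer
\cite{CH} showed that $\Sigma(p,ps+1,ps+2)$ bounds a Mazur manifold for
$p$ odd and $s\geq1$ (see also Theorem~1.6 of \cite{Sa}). In particular,
$Y=\Sigma(7,8,9)$ bounds one.

\subsection{Swirling}
The next lemma is a special case of the construction of \cite{AG}. The
formulas are short enough to be included.

\begin{lem}\label{disk-lem}
Every smooth knot $k$ in the boundary of a Mazur manifold $C$ bounds a
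topologically embedded disk $\Delta\subset C$ with
$\Delta\cap\partial C=k$, which is locally flat off one interior circle.
\end{lem}

\begin{proof}
Write $S^1=\R/\Z$ and consider the diffeomorphism
\[
\Psi\colon S^1\times S^2\times[0,\infty)\to S^1\times(B^3-0),\qquad
\Psi(\theta,x,t)=(\theta+t,\,2^{-t}x).
\]
For a smooth knot $\gamma\subset S^1\times S^2$ of degree one, put
\[
\operatorname{Sw}(\gamma)=\Psi(\gamma\times[0,\infty))\cup(S^1\times0).
\]
We claim that this set is an annulus bounded by $\gamma$ and
$S^1\times0$.

Parametrize $\gamma$ as $\gamma(s)=(s+\phi(s),x(s))$ with
$\phi\colon S^1\to\R$. Choose a smooth function
$\kappa\colon[0,\infty)\to I$ with $\kappa(0)=0$, with $\kappa(\tau)=1$
for large $\tau$, and with $|\kappa'|\max|\phi|<1$. The formulas
\[
s=\sigma-\tau,\qquad t=\tau-\kappa(\tau)\phi(s)
\]
define a diffeomorphism $(\sigma,\tau)\mapsto(s,t)$ of
$S^1\times[0,\infty)$, because for fixed $s$ the function $t$ has
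positive derivative in $\tau$. For large $\tau$ we have
$\Psi(\gamma(s),t)=(\sigma,2^{-t}x(s))$, which tends to $(\sigma,0)$
uniformly as $\tau\to\infty$. This gives a continuous bijection
$S^1\times[0,\infty]\to\operatorname{Sw}(\gamma)$, and the claim follows.

By general position, $k$ is isotopic in $\partial C$ to a knot in
$S^1\times S^2$ missing the attaching region of the 2--handle. A slide
over the 2--handle is an isotopy in $\partial C$, and can be chosen to
raise or lower the degree by one. So we may assume that $k$ has degree
one. The annuli $\operatorname{Sw}(k)$ and $\operatorname{Sw}(P)$ meet
exactly in their common boundary circle $S^1\times0$. Their union with
the core of the 2--handle is the disk $\Delta$.
\end{proof}

\subsection{Proof of Lemma~\ref{wild-lem}}
Let $C$ be a Mazur manifold bounded by $Y$, and let $\Delta$ be a disk
bounded by $J$ as in Lemma~\ref{disk-lem}. Inside
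$S^4=\partial(C\times I)$ set
\[
S=(\Delta\times\partial I)\cup(J\times I),\qquad
U=S^4-\inte\big(E\times[\tfrac13,\tfrac23]\big),
\]
and round the corners of $U$. Then $S$ is a 2--sphere in $\inte U$, and
$\partial U\cong M$. The level $\frac12$ cuts $U$ along a solid torus
into two pieces, each of which deformation retracts to a copy of $C$. It
cuts $S$ along the core of that solid torus into two disks. By the van
Kampen and Mayer--Vietoris theorems, $U$ is simply connected and
$S\to U$ is a homology isomorphism. Hence $S\to U$ is a homotopy
equivalence. \hfill$\square$

\section{Counting flat connections}\label{sec:count}

Regard $G=SU(2)$ as the unit sphere in the quaternions
$\HH=\C\oplus\C\mathbf{j}$, with Lie algebra $\fg=\Im\HH$ and inner
product $\langle a,b\rangle=-\Re(ab)$ on $\fg$. Let $\T\subset G$ be the
unit complex numbers, and let
$\T_+=\{\exp(\mathbf{i}\theta):0<\theta<\pi\}$.

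In this section $X$ is a compact connected oriented topological
4--manifold with $b_1(X)=b_2(X)=0$ whose boundary consists of six lens
spaces. Duality gives $b_3(X)=5$, so $\chi(X)=-4$. For $1\leq j\leq6$,
let $x_j\in\pi_1X$ be conjugate to the image of a generator of the
fundamental group of the $j$th lens space. Let $\zeta_j\in\T_+$ have
order dividing the order of that group. A homomorphism
$\rho\colon\pi_1X\to G$ is {\em admissible} if $\rho(x_j)$ is conjugate
in $G$ to $\zeta_j$ for all $j$.

\begin{lem}\label{parity-lem}
Let $w\in\pi_1X$. Suppose that the number of admissible homomorphisms
$\psi\colon\pi_1X\to\T$ with $\psi(x_1)=\zeta_1$ and $\psi(w)\in\T_+$ is
odd. Then some admissible $\rho\colon\pi_1X\to G$ has $\rho(w)=\pm1$.
\end{lem}

If there is no such $\rho$, we will exhibit the homomorphisms $\psi$ as
the ends of a 1--manifold.

\subsection{Twisted cohomology}\label{cohomology-subsec}
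For admissible $\rho$, let $\fg_\rho$ be the local system defined by
$\Ad\rho$. A lens space is finitely covered by $S^3$, so
$H^1(\partial X;\fg_\rho)$ and $H^2(\partial X;\fg_\rho)$ vanish. Since
no $\zeta_j$ is central, $H^0(\partial X;\fg_\rho)$ has dimension six.
It follows that $H^2(X,\partial X;\fg_\rho)\cong H^2(X;\fg_\rho)$, so by
Poincar\'e--Lefschetz duality the cup product is a non-degenerate
symmetric form on this space.

Put $d_k=\dim H^k(X,\partial X;\fg_\rho)$, and write $d^+$ and $d^-$ for
the positive and negative indices of the form. Then $d_0=0$ and
$d^++d^-=d_2$. The exact sequence of the pair, with duality, gives
$d_4-6+d_1-d_3=0$. The Euler characteristic gives
$-d_1+d_2-d_3+d_4=-12$. Therefore
\begin{equation}\label{index-eq}
2d_1-d_2=18.
\end{equation}

\subsection{Lattice connections}\label{lattice-subsec}
Compact topological manifolds have finite homotopy type \cite{KS}, so
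$(X,\partial X)$ is homotopy equivalent to a finite simplicial pair
$(K,L)$, where $L=L_1\sqcup\dots\sqcup L_6$. Order the vertices of $K$,
represent the fundamental class by a relative simplicial 4--cycle
$\xi=\sum\xi_\sigma\sigma$, and let $n_k$ be the number of
$k$--simplices of $K$ not in $L$.

\begin{defi}
A {\em lattice connection} $g$ assigns an element $g_{uv}\in G$ to each
oriented edge $uv$ of $K$, with $g_{vu}=g_{uv}^{-1}$. We also put
$g_{vv}=1$. It is {\em flat} on a subcomplex if $g_{uv}g_{vz}g_{zu}=1$
for each triangle $uvz$ of that subcomplex. A {\em gauge transformation}
replaces $g_{uv}$ by $a_u^{-1}g_{uv}a_v$, for some elements $a_v\in G$.
\end{defi}

Choose a maximal tree $T\subset K$ containing a maximal tree of each
$L_j$. Flat connections on $K$ which equal $1$ on $T$ correspond to
homomorphisms $\pi_1X\to G$. Conjugating the $x_j$ does not affect
Lemma~\ref{parity-lem}, so we take $x_j$ to be a loop in $L_j$ joined to
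the base vertex through $T$.

Let $\cA$ be the set of lattice connections which equal $1$ on $T$, are
flat on $L$, and have holonomy along $x_j$ equal to $\zeta_1$ for $j=1$
and conjugate to $\zeta_j$ for $j>1$. The tree has $n_0+5$ edges outside
$L$, so $\cA\cong(S^2)^5\times G^{\,n_1-n_0-5}$ is a closed smooth
manifold with
\begin{equation}\label{dim-eq}
\dim\cA=3(n_1-n_0)-5.
\end{equation}
Let $R\subset\cA$ be the compact set of connections which are flat on
$K$. It is the set of admissible $\rho$ with $\rho(x_1)=\zeta_1$. The
circle $\Gamma=\T/\{\pm1\}$ acts on $\HH$ by conjugation, fixing $\C$
and acting on $\C\mathbf{j}$ by the standard representation. So $\Gamma$
acts on $\cA$, fixing the $\T$--valued connections and acting freely
elsewhere.

Let $\cC\cong\fg^{n_2}$ be the Euclidean space of $\fg$--valued
functions on the ordered triangles of $K$ which vanish on $L$. Define
the {\em curvature} $f\colon\cA\to\cC$ by
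\[
f(g)_{uvz}=\Im(g_{uv}g_{vz}g_{zu}).
\]
In a neighborhood of $R$, the zero set of $f$ is $R$. For $g\in\cA$ and
$c\in\cC$ put
\begin{align*}
(\delta_gc)_{v_0v_1v_2v_3}&=\Ad(g_{v_0v_1})c_{v_1v_2v_3}
 -c_{v_0v_2v_3}+c_{v_0v_1v_3}-c_{v_0v_1v_2},\\
Q_g(c)&=\sum_{\sigma=v_0\cdots v_4}\xi_\sigma\,
 \langle c_{v_0v_1v_2},\Ad(g_{v_0v_2})c_{v_2v_3v_4}\rangle.
\end{align*}
These constructions are smooth and $\Gamma$--equivariant. For
$\rho\in R$ we identify $\cC$ with $C^2(K,L;\fg_\rho)$, the value on a
triangle being taken at its first vertex. Then $\delta_\rho$ is the
coboundary, and on the cocycles $\cZ_\rho=\ker\delta_\rho$ the quadratic
form $Q_\rho$ computes the cup square of \ref{cohomology-subsec}.

\subsection{Small curvature}
The equations $f=0$ are not independent. The following lemma is a
lattice version of the Bianchi and Chern--Weil identities.

\begin{lem}\label{curvature-lem}
Suppose that a sequence $g^m\in\cA$ converges to $\rho\in R$, that
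$\varepsilon_m=|f(g^m)|$ is non-zero, and that $f(g^m)/\varepsilon_m$
converges to $c$. Then $\delta_\rho c=0$ and $Q_\rho(c)=0$.
\end{lem}

\begin{proof}
We drop the index $m$. On each $L_j$ the connection $g$ is conjugate to
$\rho$ by an element tending to $1$. After a gauge transformation
tending to $1$, which changes neither $\varepsilon$ nor $c$, we may
assume that $g=\rho$ on $L$. The normalization on $T$ will not be used.

Let $\HH_\rho$ be the flat bundle of algebras over $K$ on which $\rho$
acts by conjugation. A {\em form} on $K$ means a smooth form on each
simplex, compatible with restriction to faces. On a simplex $\sigma$
with barycentric coordinates $\lambda_v$, define
\[
y_v=\sum_{z\in\sigma}\lambda_z\,g_{vz}\rho_{zv},\qquad
A_v=y_v^{-1}dy_v,\qquad A=\sum_{v\in\sigma}\lambda_vA_v.
\]
Here $y_v$ takes values in the fiber of $\HH_\rho$ at the vertex $v$,
and is regarded as a section over $\sigma$ by parallel transport. It
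tends to $1$, so it is eventually invertible. These formulas define an
$\HH_\rho$--valued 1--form $A$ on $K$ which vanishes on $L$. Put
$F=dA+A\wedge A$. Since $\Re$ is a trace on $\HH$,
\[
\Re(F\wedge F)=d\,\Re\big(A\wedge dA+\tfrac23A\wedge A\wedge A\big),
\]
and Stokes' theorem gives
\begin{equation}\label{cw-eq}
\int_\xi\Re(F\wedge F)=0.
\end{equation}

To find the leading term of $F$ on $\sigma$, apply to both $g$ and
$\rho$ a fixed gauge transformation making $\rho=1$ on $\sigma$. Extend
$c$ to an alternating function of triples of vertices of $\sigma$. Then
$g_{uv}\to1$ and
\[
g_{uv}g_{vz}=g_{uz}+\varepsilon\,(c_{uvz}+o(1)).
\]
Fix a vertex $u$ of $\sigma$. Multiplying by $\lambda_z$ and summing
gives
\[
g_{uv}y_v=y_u+\varepsilon\Big(\sum_z\lambda_zc_{uvz}+o(1)\Big).
\]
All these functions are affine, so here and below the errors tend to
zero together with their derivatives. The form $A_v$ is unchanged when
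$y_v$ is multiplied on the left by the constant $g_{uv}$. As $y_u\to1$,
it follows that $A_v=A_u+\varepsilon(\sum_zc_{uvz}\,d\lambda_z+o(1))$,
and hence
\[
A=A_u+\varepsilon\Big(\sum_{v,z}c_{uvz}\,\lambda_v\,d\lambda_z+o(1)\Big).
\]
Now $dA_u+A_u\wedge A_u=0$ and $A_u\to0$, so on $\sigma$
\[
F/\varepsilon\longrightarrow
\omega=\sum_{v,z}c_{uvz}\,d\lambda_v\wedge d\lambda_z.
\]
Being a limit of forms on $K$ which vanish on $L$, $\omega$ is such a
form. It is closed and $\fg_\rho$--valued, and its integral over a
triangle $uvz$ is $c_{uvz}$. Thus $c$ is a cocycle. By the simplicial de
Rham theorem, integration carries wedge products to cup products in
cohomology. (The proof in Chapter~2 of \cite{Du} uses natural chain
homotopies on simplices, so it applies to pairs with local
coefficients.) Therefore $Q_\rho(c)=-\int_\xi\Re(\omega\wedge\omega)$,
which vanishes by (\ref{cw-eq}).
\end{proof}

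\subsection{Discarding equations}

\begin{lem}\label{bundle-lem}
There is a $\Gamma$--invariant open neighborhood $\Omega$ of $R$ in
$\cA$, and a smooth $\Gamma$--invariant subbundle $V$ of
$\Omega\times\cC$, of locally constant rank, such that:
\begin{enumerate}
\item for $g\in\Omega$, $f(g)\in V_g$ if and only if $g\in R$;
\item $\dim(\cC/V_g)\leq\dim\cA-4$;
\item for $\rho\in R$, $V_\rho+\cZ_\rho=\cC$ and $V_\rho$ contains no
non-zero coboundary.
\end{enumerate}
\end{lem}

\begin{proof}
For $\rho\in R$ put $r^\pm(\rho)=\rank\delta_\rho+d^\pm$, and for $t>0$
consider the quadratic form $\pm Q_\rho(c)+t|\delta_\rho c|^2$ on $\cC$.
It is non-positive on a subspace of $\cZ_\rho$ of codimension $d^\pm$,
which has codimension $r^\pm$ in $\cC$. So its positive index is at most
$r^\pm$. For large $t$ it is positive definite on the sum of a
complement to $\cZ_\rho$ and a $d^\pm$--dimensional subspace of
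$\cZ_\rho$ on which $\pm Q_\rho$ is positive definite. So for large $t$
its positive index equals $r^\pm$. Positive definiteness is an open
condition, hence both $r^+$ and $r^-$ are lower semicontinuous on $R$.

Counting dimensions in the cochain complex gives
$\rank\delta_\rho=3(n_2-n_1+n_0)+d_1-d_2$. By (\ref{index-eq}),
\[
r^++r^-=6(n_2-n_1+n_0)+18.
\]
This sum is constant, so both summands are locally constant on $R$. Let
$\eta=1$ where $r^+\geq r^-$ and $\eta=-1$ elsewhere, and let
\begin{equation}\label{rank-eq}
r=\max(r^+,r^-)\geq3(n_2-n_1+n_0)+9.
\end{equation}
Extend $\eta$ and $r$ to locally constant invariant functions on an
invariant open neighborhood $\Omega$ of $R$. Since $R$ is compact and
the positive index is non-decreasing in $t$, one can fix $t$ so that
\[
q_g(c)=\eta Q_g(c)+t|\delta_gc|^2
\]
has exactly $r$ positive eigenvalues at each point of $R$. After
shrinking $\Omega$, the $r$ largest eigenvalues of $q_g$ are everywhere
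strictly greater than the others. Their eigenvectors span a smooth
invariant subbundle $V$.

Now (ii) follows from (\ref{dim-eq}) and (\ref{rank-eq}). For
$\rho\in R$, the form $q_\rho$ is positive definite on $V_\rho$,
vanishes on coboundaries, and is non-positive on a subspace of
$\cZ_\rho$ having codimension $r$ in $\cC$. This gives (iii).

If (i) failed on every smaller invariant neighborhood of $R$, there
would be a sequence $g^m\to\rho\in R$ with $0\neq f(g^m)\in V_{g^m}$. A
subsequence of $f(g^m)/|f(g^m)|$ would converge to a unit vector
$c\in V_\rho$. Then $q_\rho(c)>0$, whereas $q_\rho(c)=0$ by
Lemma~\ref{curvature-lem}.
\end{proof}

\subsection{Circle actions}
The last ingredient is a familiar transversality argument. Here $\C$
denotes the standard representation of the circle $\Gamma$.

\begin{lem}\label{circle-lem}
Let $\Gamma$ act smoothly on a manifold $\Omega$ without boundary,
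freely off the fixed set. Let $\cE\to\Omega$ be an equivariant vector
bundle of rank less than $\dim\Omega$, whose fibers over fixed points
are sums of trivial and standard representations. Let $s$ be a smooth
equivariant section with compact zero set. If at each fixed zero $p$ the
derivative of $s$ restricts to an isomorphism
$(T_p\Omega)^\Gamma\to\cE_p^\Gamma$, then the number of fixed zeros is
finite and even.
\end{lem}

\begin{proof}
The fixed zeros are isolated in the fixed set, so there are finitely
many. We may assume that $\Omega$ is connected and contains a fixed
zero. In equivariant coordinates near such a zero, $s$ is a map
$\R^n\oplus\C^a\to\R^n\oplus\C^b$, where
$2(a-b)=\dim\Omega-\rank\cE>0$. Add to $\cE$ the product bundle with
fiber $\C^{a-b-1}$, extending $s$ by zero, so that now $b=a-1$ at every
fixed zero.

Let $\ell$ be the direct sum of the given isomorphism of $\R^n$ and a
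coordinate projection $\C^a\to\C^{a-1}$. Replace $s$ by
$\varphi\ell+(1-\varphi)s$, where $\varphi$ is an invariant bump
function equal to $1$ near the origin. On $\R^n$ we have
$s(x)=\ell(x)+o(|x|)$, so no new fixed zeros appear if the support of
$\varphi$ is small. The zero set remains compact, and near each fixed
zero it is now a disk in $\C$, cut out transversely.

The section descends to the quotient of the free part of $\Omega$, where
a compactly supported perturbation makes it transverse to zero. Its zero
set there is a 1--manifold without boundary, with one end for each fixed
zero and no other ends. The number of ends is even.
\end{proof}

\subsection{Proof of Lemma~\ref{parity-lem}}
Suppose that $\rho(w)\neq\pm1$ for all $\rho\in R$. Represent $w$ by an
edge loop, and write the holonomy of $g\in\cA$ along this loop as
$\alpha(g)+\beta(g)\mathbf{j}$ with $\alpha(g),\beta(g)\in\C$. Take
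$\Omega$ and $V$ from Lemma~\ref{bundle-lem}, and let
$\Omega_+\subset\Omega$ be the invariant open set where $\alpha$ lies in
the open upper half plane. Over $\Omega_+$ consider
\[
\cE=(\cC/V)\oplus\C,\qquad s(g)=\big(f(g)\bmod V_g,\ \beta(g)\big).
\]
This is an equivariant section of a bundle of rank at most $\dim\cA-2$,
with zero set $\{\rho\in R:\rho(w)\in\T_+\}$. The zero set is compact,
because $\rho(w)$ is never an endpoint of $\T_+$. The fixed zeros are
exactly the homomorphisms $\psi$ counted in Lemma~\ref{parity-lem}.

It remains to check the derivative at such a $\psi$. The invariant part
of $\fg_\psi$ is the constant system $\R\mathbf{i}$, so
$\cC^\Gamma=C^2(K,L;\R)$ and $\cZ_\psi^\Gamma$ is the space of ordinary
relative cocycles. These are all coboundaries, since $b_2(X)=0$. By
Lemma~\ref{bundle-lem}(iii) and averaging over $\Gamma$, the projection
$\cZ_\psi^\Gamma\to\cE_\psi^\Gamma$ is an isomorphism.

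The space $(T_\psi\cA)^\Gamma$ consists of the real 1--cochains
vanishing on $L\cup T$, and the derivative of $f$ on this space is the
ordinary coboundary. This map is injective, because $b_1(X)=0$ and a
coboundary vanishing on $T$ is zero. Its image is all of
$\cZ_\psi^\Gamma$, because any relative 1--cochain can be made to vanish
on $T$ by adding the coboundary of a function which is constant on each
$L_j$. So Lemma~\ref{circle-lem} applies, and the number of
homomorphisms $\psi$ is even, contrary to hypothesis. \hfill$\square$

\section{Proof of Lemma~\ref{weight-lem}}\label{sec:weight}

The Seifert fibration of $M$ has six exceptional fibers, so filling in
its fibers with disks turns $W$ into an orbifold with six singular
points. Lemma~\ref{parity-lem} will be applied to the complement of
these points. The multiplicities $7$, $8$ and $9$ were chosen so that
the resulting count is three.

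\begin{proof}
Let $h$ be the class of a regular fiber of $E$. The standard
presentation of a Seifert group gives
\[
\pi_1E/\langle h\rangle=\langle x_1,x_2,x_3\mid x_1^7=x_2^8=x_3^9=1\rangle,
\]
where $x_1x_2x_3$ is represented by the boundary of the base disk. The
meridian $\mu$ of the regular fiber $J$ projects homeomorphically to
this boundary, so with a suitable orientation $\mu=x_1x_2x_3$ modulo
$h$. Since $Y$ is a homology sphere, $H_1(E)\cong\Z$ is generated by
$\mu$. By the Mayer--Vietoris sequence the folding map $M\to E$ is an
isomorphism on $H_1$. In particular the copies $x_4,x_5,x_6$ of
$x_1,x_2,x_3$ in the other half of $M$ are homologous to $x_1,x_2,x_3$,
respectively. Also $H_1(W,M)\cong H^3(W)=0$, so $H_1(M)\to H_1(W)$ is an
isomorphism.

The circle action on $Y$ gives a circle action on $M$ with orbit space
$S^2$. The quotient $(M\times D^2)/S^1$ by the diagonal action has
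boundary $M$ and deformation retracts to its zero section
$(M\times0)/S^1=S^2$. It is an orientable manifold except at six points,
where it is a cone on a lens space; the orders are $7,8,9,7,8,9$. Remove
open cones about these points and call the result $X_0$. Then
$\chi(X_0)=-4$.

The complement of the zero section is $M\times(0,1]$, and a meridian of
the zero section is $h$. So $\pi_1X_0$ is obtained from $\pi_1M$ by
killing $h$. In the same way, the fundamental group of the $j$th lens
space is obtained by killing $h$ in the fundamental group of a
neighborhood of the $j$th exceptional fiber, and so it is generated
by~$x_j$.

Put $X=W\cup_MX_0$. Then $\pi_1X$ is the quotient of $\pi_1W$ by the
normal closure of $h$, and
\[
H_1(X)\cong\Z_7\oplus\Z_8\oplus\Z_9,
\]
with generators $x_1,x_2,x_3$. Thus $b_1(X)=0$ and $b_3(X)=5$. Since
$\chi(X)=\chi(W)+\chi(X_0)=-4$, also $b_2(X)=0$. So $X$ is as in
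Section~\ref{sec:count}, and we take
\[
\zeta_1=\zeta_4=\exp\tfrac{2\pi\mathbf{i}}7,\qquad
\zeta_2=\zeta_5=\exp\tfrac{2\pi\mathbf{i}}8,\qquad
\zeta_3=\zeta_6=\exp\tfrac{2\pi\mathbf{i}}9.
\]

Suppose that $w$ normally generates $\pi_1W$. Then $w$ generates
$H_1(W)$, and after possibly inverting it we may assume that it is
homologous to $\mu$. There are exactly four admissible homomorphisms
$\psi\colon\pi_1X\to\T$ with $\psi(x_1)=\zeta_1$, given by
$\psi(x_2)=\zeta_2^{\pm1}$ and $\psi(x_3)=\zeta_3^{\pm1}$. Their values
on $w$ are $\exp(2\pi\mathbf{i}\,m/504)$, where
\[
m=72\pm63\pm56\in\{191,\ 79,\ 65,\ -47\}.
\]
Exactly three of these values lie in $\T_+$. By Lemma~\ref{parity-lem}
there is an admissible $\rho$ with $\rho(w)=\pm1$. Since $w$ normally
generates $\pi_1X$, the image of $\rho$ lies in $\{\pm1\}$. This is
impossible, as $\rho(x_1)$ has order $7$.
\end{proof}

\section{Proof of Theorem~\ref{main-thm}}\label{sec:main}

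Take $S\subset U\subset S^4$ from Lemma~\ref{wild-lem}, place $\infty$
outside $U$, and let $e\colon S^2\to S$ be a homeomorphism. Any map
sufficiently close to $e$ is homotopic to $e$ in $\inte U$, so the first
assertion of the theorem follows from (i).

\subsection*{Proof of (i)}
Suppose that $S'\subset\inte U$ is a tame sphere whose inclusion is a
homotopy equivalence. Let $N\subset\inte U$ be a neighborhood of $S'$ as
in \ref{tame-subsec}, and put
\[
W_0=U-\inte N,\qquad W_1=S^4-\inte N.
\]
Glue disjoint copies of these manifolds along $\partial N$, reversing
the orientation of the second, to get a compact oriented topological
4--manifold $W$ with $\partial W=\partial U\cong M$. By excision,
\[
H_*(W,W_1)\cong H_*(W_0,\partial N)\cong H_*(U,N)=0.
\]
By Alexander duality $W_1$ has the homology of a circle, and therefore
so does $W$.

Attaching the simply connected manifold $N$ to $W_0$ or to $W_1$ gives a
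simply connected manifold, namely $U$ or $S^4$. By van Kampen's theorem,
the image of $\pi_1\partial N$ normally generates both $\pi_1W_0$ and
$\pi_1W_1$, and hence it normally generates $\pi_1W$. But
$\pi_1\partial N$ is normally generated by one element. This contradicts
Lemma~\ref{weight-lem}.

\subsection*{Proof of (ii)}
The set in question is the complement of the closure of the tame
embeddings, so it is open. To prove that it is dense, it suffices to
find one of its members arbitrarily close to a given tame embedding
$e_0$.

Choose an arbitrarily small ball $B\subset\R^4$ meeting $e_0(S^2)$ in a
standard disk, and a ball $B_0\subset\inte U$ meeting $S$ in a standard
disk, both with bicollared boundary. By the generalized Schoenflies
theorem \cite{Br}, the closures of their complements in $S^4$ are also
balls. Choose a homeomorphism $\partial B\to\partial B_0$ which matches
the two unknotted circles. By coning, it extends to a homeomorphism
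$\Phi$ of $S^4$ with
\[
\Phi(B)=S^4-\inte B_0,\qquad\Phi(S^4-\inte B)=B_0.
\]
Let $D=e_0^{-1}(B)$. Define an embedding $e_1$ which agrees with $e_0$
off $\inte D$ and which maps $D$ homeomorphically onto the disk
$\Phi^{-1}(S-\inte B_0)\subset B$. The distance from $e_1$ to $e_0$ is
at most the diameter of $B$.

The map $\Phi e_1$ takes $D$ homeomorphically onto $S-\inte B_0$, and
takes the rest of $S^2$ into the ball $B_0$. It is therefore homotopic
in $\inte U$ to a homeomorphism onto $S$. If a tame embedding $e_2$ were
sufficiently close to $e_1$, then $\Phi e_2$ would be a tame embedding
homotopic to $\Phi e_1$ in $\inte U$, contradicting (i). Hence $e_1$ is
not a limit of tame embeddings. \hfill$\square$

\end{document}
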